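\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Poisson}{\mathcal{P}}

\begin{document}

\title{Cauchy laws, and lower bounds for Lebesgue constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao recently proved that the Lebesgue function $\lambda$ of any $n$ interpolation nodes in $[-1,1]$ obeys $\sup_I \lambda \geq \frac{2}{\pi}\log n - O(1)$ and $\int_I \lambda \geq \frac{4|I|}{\pi^2}\log n - o(\log n)$ on each fixed subinterval $I$. We give a short proof of both bounds. The idea is to write the reciprocal of the node polynomial as a difference of two functions that are Cauchy distributed with respect to harmonic measure. No Bernstein-type inequality is needed, nor any information on how the nodes are distributed.

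The proof also improves the second error term to $O(1)$, and makes the dependence on $I$ explicit. As a by-product we obtain an almost everywhere lower bound conjectured by Erd\H{o}s.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lebesgue functions, and a problem of Erd\H{o}s and Tur\'an}

Let $n \geq 2$, let $x_1 < \dots < x_n$ be \emph{nodes} in $[-1,1]$, and write
$$ P(z) \coloneqq \prod_{k=1}^n (z-x_k), \qquad w_k \coloneqq \frac{1}{|P'(x_k)|}. $$
The \emph{Lebesgue function} of Lagrange interpolation at these nodes is the continuous function given away from the nodes by
\begin{equation}\label{lambda-def}
\lambda(t) \coloneqq \sum_{k=1}^n \left| \prod_{j \neq k} \frac{t-x_j}{x_k-x_j} \right| = |P(t)| \sum_{k=1}^n \frac{w_k}{|t-x_k|}.
\end{equation}

Faber \cite{faber} showed that $\sup_{[-1,1]} \lambda \gg \log n$ for every choice of nodes. After work of Bernstein \cite{bernstein} and of Erd\H{o}s and Tur\'an \cite{et}, Erd\H{o}s \cite{erdos} reached the bound $\frac{2}{\pi} \log n - O(1)$, and V\'ertesi \cite{vertesi} found the optimal constant term. Erd\H{o}s and Tur\'an asked whether the coefficient $\frac{2}{\pi}$ persists on a fixed subinterval $I$. Erd\H{o}s \cite{cluj} also conjectured that the Chebyshev nodes asymptotically minimize $\int_{-1}^1 \lambda$; for these nodes the integral is $\frac{8}{\pi^2}\log n + O(1)$ \cite{bgt}. Erd\H{o}s and Szabados \cite{esz} obtained the correct order of magnitude, $\int_I \lambda \gg |I| \log n$.

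The sharp coefficients were established by Tao \cite[Theorem 1.10]{tao}, who proved that for fixed $I$ and large $n$,
\begin{equation}\label{tao-bounds}
\sup_{t \in I} \lambda(t) \geq \frac{2}{\pi} \log n - O_I(1), \qquad \int_I \lambda(t)\,dt \geq \frac{4|I|}{\pi^2} \log n - o(\log n).
\end{equation}
His is the only proof we know of. It begins by using potential theory to find the local density of the nodes. The first bound then needs a local version of Bernstein's inequality and a separate residue argument at microscopic scales. The second needs a Littlewood--Paley estimate and a weighted residue theorem.

\subsection{Main results}

We give a proof that avoids all of these steps and yields slightly more.

\begin{theorem}[Main theorem]\label{main}
There is an absolute constant $C$ such that the following hold for all $n \geq 2$, all nodes $x_1 < \dots < x_n$ in $[-1,1]$, and all intervals $I \subset [-1,1]$ of positive length.
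\begin{itemize}
\item[(i)] (Sup norm bound) $\displaystyle \sup_{t \in I} \lambda(t) \geq \frac{2}{\pi} \log(n|I|) - C$.
\item[(ii)] (Integral bound) $\displaystyle \frac{1}{|I|} \int_I \lambda(t)\,dt \geq \frac{4}{\pi^2} \log(n|I|) - C$.
\end{itemize}
\end{theorem}

For fixed $I$ this contains \eqref{tao-bounds}, with $o(\log n)$ improved to $O_I(1)$. That improvement was suggested as plausible in \cite[Remark 1.15]{tao}. We do not determine the best constant terms.

The method also settles a conjecture of Erd\H{o}s \cite[p.~68]{cluj} that is left open in \cite[Remark 1.12]{tao}. This result plays no role in the proof of Theorem \ref{main}, and is postponed to the last section.

\begin{theorem}[Lower bound at almost every point]\label{ae}
Choose $n$ nodes in $[-1,1]$ for each $n$, and let $\lambda^{(n)}$ be their Lebesgue function. Then $\limsup_{n \to \infty} \lambda^{(n)}(t)/\log n \geq \frac{2}{\pi}$ for almost every $t \in [-1,1]$.
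\end{theorem}

\subsection{Proof sketch, and a trigonometric toy model}

For $z = x+iy$ in the upper half-plane, define
\begin{equation}\label{h-def}
F(z) \coloneqq \sum_{k=1}^n \frac{w_k}{x_k - z}, \qquad h(z) \coloneqq \Im F(z) = \sum_{k=1}^n \frac{w_k\, y}{|z-x_k|^2} > 0.
\end{equation}
Since $\int_0^\infty \frac{dy}{a^2+y^2} = \frac{\pi}{2|a|}$, formula \eqref{lambda-def} becomes an integral over scales:
\begin{equation}\label{scales}
\lambda(t) = \frac{2}{\pi} \int_0^\infty |P(t)|\, h(t+iy)\, \frac{dy}{y}
\end{equation}
whenever $t$ is not a node. So we want to show that, at each scale $y$ from $1/n$ to $|I|$, the product $|P| h$ has local supremum at least about $1$ and local mean at least about $\frac{2}{\pi}$.

The partial fraction expansion of $1/P$ has the same coefficients as that of $F$, except that their signs alternate. Hence one of $F \pm 1/P$ is twice the sum over even $k$ in \eqref{h-def}, and the other is twice the sum over odd $k$. By a classical lemma, each such sum has exactly a Cauchy distribution with respect to harmonic measure, wherever the nodes may be. A comparison with Chebyshev polynomials shows that the two distributions nearly coincide when $y$ is much larger than $1/n$. After normalizing, we get
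$$ |P| h = \frac{2}{|f_+ - f_-|} $$
with $f_+, f_-$ close to standard Cauchy variables. Now, for \emph{any} coupling of two standard Cauchy variables, the right-hand side has supremum at least $1$ and mean at least $\frac{2}{\pi}$. These are the two constants we need, and the errors turn out to be integrable against $dy/y$.

\begin{example}[Sinusoid]
In the toy model $P(t) = \cos t$ one has $F(t) = \tan t$, and $h(x+iy) \to 1$ as $y \to \infty$. Here $f_\pm(t) = \tan t \pm \sec t = \tan(\frac{t}{2} \pm \frac{\pi}{4})$. For uniformly distributed $t$ these are standard Cauchy variables coupled by $f_- = -1/f_+$, and $2/|f_+-f_-| = |\cos t|$ attains both bounds.
\end{example}

\subsection{Acknowledgments}

We owe two points of strategy to \cite{tao}: averaging the kernel $1/|t-x_k|$ over scales so as to separate $|P|$ from the weights $w_k$, and evaluating $\lambda$ at a weighted maximum of $|P|$. Our weight, the distance to the boundary, is a standard device, familiar from Landau's proof of Bloch's theorem. Lemma \ref{cauchy} goes back to Boole \cite{boole} and Loomis \cite{loomis}; for its formulation with Cauchy laws see \cite{pw}, \cite{letac}. The function $g$ in Lemma \ref{dual} is a Kantorovich potential for one-dimensional optimal transport with Coulomb cost, as studied in \cite{bdg}, \cite{cfk}. The symmetrization in Section \ref{ae-sec} comes from \cite{esz} and is also used in \cite{tao}. All the lemmas are proved below, using only standard facts about the Poisson kernel and the Fourier transform.

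\subsection{Notation}

We write $X = O(Y)$, $X \ll Y$ or $Y \gg X$ if $|X| \leq CY$ for an absolute constant $C$. A subscript, as in $O_I(1)$, permits dependence on that parameter. The Lebesgue measure of $E$ is $|E|$. For $t \in I$, we write $d(t)$ for the distance from $t$ to the endpoints of $I$.

\section{Some harmonic analysis and calculus}

\subsection{Harmonic measure}

The harmonic measure of $z = x+iy$ in the upper half-plane is the Cauchy distribution
$$ d\omega_z(t) = \Poisson_y(x-t)\,dt, \qquad \Poisson_y(s) \coloneqq \frac{y}{\pi(s^2+y^2)}. $$
A bounded harmonic function on the half-plane is the integral of its boundary values against $\omega_z$. We will use the tail bound
\begin{equation}\label{tail}
\omega_z(\{t : |t-x| > r\}) = \frac{2}{\pi} \arctan \frac{y}{r} \leq \frac{y}{r}.
\end{equation}
If $\phi \colon \R \to [-1,1]$ is Borel measurable and $\Im \zeta > 0$, then
\begin{equation}\label{lip}
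\int_\R \phi\,d\omega_\zeta = \int_\R \phi\,d\omega_i + O(|\zeta - i|).
\end{equation}
Indeed, the left-hand side is harmonic in $\zeta$ and bounded by $1$, so its gradient is $O(1)$ for $|\zeta-i| \leq \frac12$; for other $\zeta$ the claim is trivial. Finally, since $h(x+iy) = \pi \sum_k w_k \Poisson_y(x-x_k)$ and $\Poisson_y * \Poisson_{y'} = \Poisson_{y+y'}$, we have
\begin{equation}\label{semigroup}
h(t+i(y+y')) = \int_\R h(x+iy)\, \Poisson_{y'}(t-x)\,dx.
\end{equation}

\begin{lemma}[Preservation of Cauchy laws]\label{cauchy}
Let $f(\zeta) = c + \sum_{k=1}^n \frac{c_k}{x_k-\zeta}$, where $c$ is real and the $c_k$ are non-negative and not all zero. If $\Im z > 0$, then $\Im f(z) > 0$, and $f$ pushes $\omega_z$ forward to $\omega_{f(z)}$.
\end{lemma}

\begin{proof}
The first claim is clear. For $\xi \geq 0$, the functions $e^{i\xi f(\zeta)}$ and $e^{i\xi\zeta}$ are therefore bounded and holomorphic in the upper half-plane, so
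$$ \int_\R e^{i\xi f(t)}\,d\omega_z(t) = e^{i\xi f(z)} = \int_\R e^{i\xi s}\,d\omega_{f(z)}(s). $$
Conjugating shows that the two integrals also agree for $\xi<0$. Thus the two probability measures have the same Fourier transform.
\end{proof}

\subsection{An elementary inequality}

\begin{lemma}[Splitting a reciprocal]\label{dual}
For $a \geq 0$ let $g(a) \coloneqq \frac{\pi}{4} - \arctan a + \frac{a}{1+a^2}$. Then $|g| \leq \frac{\pi}{4}$, and for $a,b \geq 0$ not both zero,
$$ \frac{2}{a+b} \geq g(a) + g(b). $$
\end{lemma}

\begin{proof}
By continuity we may take $a,b>0$. We have $g'(a) = -2/(a+1/a)^2$, so $g$ decreases from $\frac{\pi}{4}$ to $-\frac{\pi}{4}$. For fixed $b$, the derivative of $\frac{2}{a+b} - g(a) - g(b)$ in $a$ is
$$ \frac{2}{(a+1/a)^2} - \frac{2}{(a+b)^2}, $$
which has the sign of $b - 1/a$. The minimum is thus at $a = 1/b$. It equals zero, because $g(1/b) + g(b) = \frac{2b}{1+b^2} = \frac{2}{1/b+b}$.
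\end{proof}

\section{Bounds at a single scale}

Throughout this section $z = x+iy$ with $x \in [-1,1]$ and $y>0$. For a real polynomial $q$ of degree at most $n$, we have the partial fraction expansion
\begin{equation}\label{partial}
\frac{q(\zeta)}{P(\zeta)} = c_q - \sum_{k=1}^n \frac{q(x_k)}{P'(x_k)} \frac{1}{x_k-\zeta},
\end{equation}
where $c_q$ is the (real) coefficient of $\zeta^n$ in $q$. The next lemma is the source of the scale $1/n$.

\begin{lemma}[Growth off the real axis]\label{growth}
We have $h(z) |P(z)| \geq ny/8$.
\end{lemma}

\begin{proof}
Let $T_j(\cos\theta) = \cos j\theta$ be the Chebyshev polynomials. Take $q(\zeta) \coloneqq T_j(\frac{\zeta-x}{2})$ with $j \in \{n-1,n\}$. Since $|x_k-x| \leq 2$, we have $|q(x_k)| \leq 1$ for all $k$. Taking imaginary parts in \eqref{partial} gives
\begin{equation}\label{imag}
\left| \Im \frac{q(z)}{P(z)} \right| \leq h(z).
\end{equation}
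Write $y/2 = \sinh \tau$, so that $iy/2 = \cos(\frac{\pi}{2} - i\tau)$ and
$$ q(z) = \cos \frac{j\pi}{2} \cosh j\tau + i \sin \frac{j\pi}{2} \sinh j\tau. $$
This is real for one choice of $j$ and purely imaginary for the other. In both cases $|q(z)| \geq \sinh j\tau \geq j \sinh \tau \geq ny/4$. So by \eqref{imag}, both the real and the imaginary part of $1/P(z)$ have magnitude at most $4h(z)/(ny)$.
\end{proof}

\begin{proposition}[Bounds at a single scale]\label{single}
Let $E \subset [-1,1]$ have positive measure, and put $\delta \coloneqq \omega_z(\R \setminus E) + \frac{1}{ny}$.
\begin{itemize}
\item[(i)] (Sup norm bound) $\displaystyle h(z) \sup_{E} |P| \geq 1 - O(\delta)$.
\item[(ii)] (Integral bound) $\displaystyle h(z) \int_E |P|\,d\omega_z \geq \frac{2}{\pi} - O(\delta)$.
\end{itemize}
\end{proposition}

\begin{proof}
Keeping $z$ fixed, define
$$ f_\pm(\zeta) \coloneqq \frac{1}{h(z)} \left( F(\zeta) - \Re F(z) \pm \frac{1}{P(\zeta)} \right). $$
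For every real $t$ other than the nodes, we have
\begin{equation}\label{difference}
h(z)|P(t)| = \frac{2}{|f_+(t) - f_-(t)|} \geq \frac{2}{|f_+(t)| + |f_-(t)|}.
\end{equation}
By \eqref{partial} with $q=1$, the function $f_\pm$ has the form in Lemma \ref{cauchy}, with
$$ c_k = \frac{1}{h(z)} \left( \frac{1}{|P'(x_k)|} \mp \frac{1}{P'(x_k)} \right) \geq 0. $$
These coefficients are not all zero, since $n \geq 2$ and the $P'(x_k)$ alternate in sign. So $f_\pm$ pushes $\omega_z$ forward to $\omega_{f_\pm(z)}$. By Lemma \ref{growth},
$$ f_\pm(z) = i \pm \frac{1}{h(z)P(z)} = i + O\left(\frac{1}{ny}\right). $$
Hence \eqref{lip} shows that for every Borel function $\phi \colon [0,\infty) \to [-1,1]$,
\begin{equation}\label{law}
\int_E \phi(|f_\pm|)\,d\omega_z = \int_\R \phi(|s|)\,d\omega_i(s) + O(\delta) = \frac{2}{\pi} \int_0^{\pi/2} \phi(\tan \theta)\,d\theta + O(\delta).
\end{equation}

For (i), let $A \coloneqq h(z) \sup_E |P| > 0$. By \eqref{difference}, at almost every point of $E$ at least one of $|f_+|, |f_-|$ is at least $1/A$. Applying \eqref{law} to the indicator function of $[1/A,\infty)$, we get
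$$ 1 - \delta \leq \omega_z(E) \leq \frac{4}{\pi} \arctan A + O(\delta). $$
By concavity, $\frac{4}{\pi}\arctan A \leq 1 + \frac{2}{\pi}(A-1)$. Thus $A \geq 1 - O(\delta)$.

For (ii), we combine \eqref{difference}, Lemma \ref{dual}, and \eqref{law} with $\phi = g$:
\begin{align*}
h(z) \int_E |P|\,d\omega_z &\geq \int_E \bigl(g(|f_+|) + g(|f_-|)\bigr)\,d\omega_z \\
&= \frac{4}{\pi} \int_0^{\pi/2} \left( \frac{\pi}{4} - \theta + \sin\theta\cos\theta \right) d\theta + O(\delta) = \frac{2}{\pi} + O(\delta). \qedhere
\end{align*}
\end{proof}

\section{Proof of the main theorem}

We may assume that $I$ is closed. To sum over scales we use the following observation. If $0 < c \leq 1$, $d>0$, and $u \geq 0$ obeys $u(y) \geq c - O(\sqrt{y/d} + \frac{1}{ny})$ for $0<y<d$, then
\begin{equation}\label{sum}
\int_0^d u(y)\,\frac{dy}{y} \geq c \log(nd) - O(1).
\end{equation}
For $d \leq 1/n$ this is trivial, and otherwise it follows by integrating over $[1/n,d]$.

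\subsection{The integral bound}

Replace $y$ by $2y$ in \eqref{scales}, apply \eqref{semigroup} with $y'=y$, and integrate over $t \in I$. Tonelli's theorem gives
$$ \int_I \lambda(t)\,dt = \frac{2}{\pi} \int_\R \int_0^\infty \left( h(x+iy) \int_I |P|\,d\omega_{x+iy} \right) \frac{dy}{y}\,dx. $$
The expression in parentheses is non-negative. For $x$ in the interior of $I$, it is at least $\frac{2}{\pi} - O(\frac{y}{d(x)} + \frac{1}{ny})$, by Proposition \ref{single}(ii) and \eqref{tail}. So by \eqref{sum},
$$ \int_I \lambda(t)\,dt \geq \frac{4}{\pi^2} \int_I \log(n\,d(x))\,dx - O(|I|) = \frac{4|I|}{\pi^2} \log \frac{n|I|}{2e} - O(|I|). $$
This proves Theorem \ref{main}(ii). \qed

\subsection{The sup norm bound}

Let $\kappa>0$ be a small absolute constant. We may assume that $n|I| \geq \kappa^{-2}$, since otherwise the claim is trivial for large $C$. Choose $x_* \in I$ at which $d(t)|P(t)|$ attains its maximum $M>0$ on $I$, and write $d_* \coloneqq d(x_*)$. Then $d_* > 0$ and $|P(x_*)| = M/d_*$, so $x_*$ is not a node.

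Let $x$ be an interior point of $I$, let $0<y<d(x)$, and set $r \coloneqq \sqrt{y\,d(x)}$. On $E \coloneqq [x-r,x+r] \subset I$ we have $|P| \leq M/(d(x)-r)$. Since $y/r = r/d(x) = \sqrt{y/d(x)}$, Proposition \ref{single}(i) and \eqref{tail} give
\begin{equation}\label{key}
\frac{M}{d(x)}\, h(x+iy) \geq 1 - O\left( \sqrt{\frac{y}{d(x)}} + \frac{1}{ny} \right).
\end{equation}
We use this twice. First take $x = x_*$. By \eqref{sum},
\begin{equation}\label{small}
\int_0^{d_*} |P(x_*)|\, h(x_*+iy)\,\frac{dy}{y} \geq \log(nd_*) - O(1).
\end{equation}

This loses $\log(|I|/d_*)$ when $x_*$ is near an endpoint, but in that case the large scales make up the loss. Let $m$ be the midpoint of $I$, and apply \eqref{key} at $z_0 \coloneqq m + i\kappa|I|$. The error term is $O(\sqrt{\kappa})$, so fixing $\kappa$ small enough gives $M h(z_0) \geq |I|/4$. For $|I| \leq y \leq 2|I|$ and every $k$, we have
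$$ |x_*+iy-x_k| \leq |z_0-x_k| + 3|I| \leq (1+3/\kappa)|z_0-x_k|, $$
so $h(x_*+iy) \gg h(z_0)$ by \eqref{h-def}. Hence, for some absolute constant $c_0>0$,
\begin{equation}\label{large}
\int_{|I|}^{2|I|} |P(x_*)|\, h(x_*+iy)\,\frac{dy}{y} \geq c_0 \frac{|I|}{d_*}.
\end{equation}
The ranges of integration in \eqref{small} and \eqref{large} are disjoint. Writing $s \coloneqq |I|/d_*$, we conclude from \eqref{scales} that
$$ \frac{\pi}{2} \lambda(x_*) \geq \log(n|I|) + (c_0 s - \log s) - O(1). $$
As $c_0 s - \log s \geq 1 + \log c_0$ for all $s>0$, this proves Theorem \ref{main}(i). \qed

\section{The bound at almost every point}\label{ae-sec}

If Theorem \ref{ae} fails, then there are $c<\frac{2}{\pi}$ and a set $E \subset [-1,1]$ of positive measure on which $\lambda^{(n)} \leq c \log n$ for all $n$ beyond a fixed threshold. Fix a small $\eps>0$, take $n$ large, and put $\eta \coloneqq 1/(\eps n)$.

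Since $\Poisson_y$ is an approximate identity, $\gamma(y) \coloneqq \int_E \omega_{x+iy}(\R \setminus E)\,dx$ tends to zero as $y \to 0$. Fix $y_0>0$, independent of $n$, with $\gamma \leq \eps|E|$ on $(0,y_0]$. Let
$$ G \coloneqq \{x \in E : \omega_{x+i\eta}(\R \setminus E) \leq \eps\}. $$
By Markov's inequality, $|E \setminus G| \leq \gamma(\eta)/\eps \leq \eps|E|$ for large $n$.

Let $x \in G$, and set $E_x \coloneqq E \cap [x-\eta/\eps,x+\eta/\eps]$. By \eqref{tail} we have $\omega_{x+i\eta}(\R \setminus E_x) \leq 2\eps$. So Proposition \ref{single}(i) provides $t \in E_x$ with $|P(t)|\, h(x+i\eta) \geq 1-O(\eps)$. For $y \geq \eta/\eps^2$ we have $|t-x| \leq \eps y$, and therefore $h(t+iy) = (1+O(\eps))h(x+iy)$ by \eqref{h-def}. Thus \eqref{scales} gives
\begin{equation}\label{ratio}
c \log n \geq \lambda^{(n)}(t) \geq \left(\frac{2}{\pi} - O(\eps)\right) \int_{\eta/\eps^2}^{y_0} \frac{h(x+iy)}{h(x+i\eta)}\,\frac{dy}{y}.
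\end{equation}
For $\eta < y \leq y_0$, we use \eqref{semigroup}, then symmetrize in $x,x'$ using $a + 1/a \geq 2$:
\begin{align*}
\int_G \frac{h(x+iy)}{h(x+i\eta)}\,dx &\geq \int_G \int_G \frac{h(x'+i\eta)}{h(x+i\eta)}\, \Poisson_{y-\eta}(x-x')\,dx'\,dx \\
&\geq \int_G \int_G \Poisson_{y-\eta}(x-x')\,dx'\,dx \\
&\geq |E| - \gamma(y-\eta) - 2|E \setminus G| \geq (1-3\eps)|E|.
\end{align*}
Integrating \eqref{ratio} over $x \in G$ now yields $c \log n \geq (\frac{2}{\pi} - O(\eps)) \log(\eps^3 y_0 n)$. This is false if $\eps$ is small enough and $n$ is large, which proves Theorem \ref{ae}. \qed

\end{document}
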